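\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\diam}{\operatorname{diam}}

\title{Self-similar sets and projections with interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost every orthogonal projection of a planar self-similar set of dimension greater than one contains an interval. No separation condition is assumed, and the rotations are arbitrary. We also show that if $K,K'\subseteq\R$ are self-similar sets whose dimensions add up to more than one, then $K+tK'$ contains an interval for almost every $t$. Consequently, Palis's conjecture on sums of Cantor sets holds for Lebesgue almost every pair of affine Cantor sets. Both results come from finding a measure on the set whose typical projection has a H\"older continuous density.
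\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Marstrand's theorem \cite{Mar54} says that a planar Borel set of dimension greater than one has projections of positive length in almost every direction. Positive length cannot in general be improved to non-empty interior, even for sets of dimension two; see \cite{Mat15}. The interior theorem of Peres and Schlag \cite{PS00} for projections onto lines requires dimension greater than two, so it says nothing in the plane. The known counterexamples are far from self-similar, which leads to the following problem.

\begin{question}\label{projQ}
If $K\subseteq\R^2$ is self-similar and $\dim(K)>1$, does almost every orthogonal projection of $K$ contain an interval?
\end{question}

For product sets, the problem originates in the theory of homoclinic bifurcations. Palis \cite{Pal87} conjectured that the arithmetic sum of a typical pair of dynamically defined Cantor sets either has measure zero or contains an interval, and he asked this in particular for affine Cantor sets; see also \cite{PT93}. Moreira and Yoccoz \cite{MY01} proved the conjecture for an open and dense set of nonlinear pairs. Their proof uses nonlinearity, as well as perturbations with a very large number of independent parameters. Neither is available in the affine setting.

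\begin{question}\label{sumQ}
If $K,K'\subseteq\R$ are affine Cantor sets with $\dim(K)+\dim(K')>1$, does $K+tK'$ contain an interval for almost every $t$?
\end{question}

We answer both questions affirmatively in Theorems \ref{mainthm} and \ref{sumthm}.

Intervals were previously known to appear under additional geometric assumptions, such as Newhouse's thickness condition \cite{New79}, or in the presence of additional freedom. Takahashi \cite{Tak19} obtained them for homogeneous Cantor sets after a small perturbation that may increase the number of generating maps. Rams and Simon \cite{RS15} treated fractal percolation. For a fixed self-similar set, the closest results that we know concern integrability. Shmerkin and Solomyak \cite{SS16} proved that typical projections and convolutions of homogeneous self-similar measures have densities in $L^q$ for some $q>1$. Shmerkin \cite{Shm19} proved that they have Frostman exponents arbitrarily close to one, and we rely on this result. Neither property forces the support to contain an interval. At the critical dimension one, the corresponding problem is to measure how small the projections are; see \cite{Dab24,Mar25}.

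Our first reduction is one that Davey, Ghinassi and Wilson \cite{DGW24} use to place large parts of a self-similar $1$-set on a Lipschitz graph. Following Peres and Shmerkin \cite{PSh09}, they pass to a subsystem in which all pieces of a generation are translates of one another. They then choose a direction in which the projections of many pieces are well separated. When the dimension exceeds one, the projected pieces must overlap heavily. However, their \emph{base points} still have separated projections at a finer scale. Since the pieces are translates, a single point at which the projected measure oscillates then produces exponentially many \emph{distinct} such points for the projection of one piece.

To profit from this, we need to know that such points are very rare. We prove that in an average direction there are at most about $2^{\eps N}$ intervals of length $2^{-N}$ on which the projected measure oscillates appreciably at frequency $2^N$. This is a high moment estimate, and it comes from an additive energy bound for slices of the set. The moment expansion is in the spirit of decoupling for Cantor sets \cite{LW18,CDGJLM22}. The energy bound is a variant of the flattening theorems in \cite{Hoc14,Shm19,RoS20,Kha23}. We prove it directly, using the Berry--Esseen theorem at each scale, a device that we take from Hochman \cite{Hoc14}.

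Throughout, ``typical'' refers to Lebesgue measure. We do not decide whether Palis's dichotomy holds for an open and dense set of affine pairs, or for all of them.

\subsection{Organization of the article}

Section \ref{S:results} states the results. Section \ref{S:prelim} collects what we need about iterated function systems and introduces a class of measures that covers both questions. The energy bound is proved in Section \ref{S:energy}, and Section \ref{S:criterion} turns it into a general criterion for continuity of projections. We apply the criterion to rotation-free systems in Section \ref{S:norot}, to systems with rotations in Section \ref{S:rot}, and to sums in Section \ref{S:sums}.

\subsection{Notation}

We identify $\R^2$ with $\C$ and write $x(z),y(z)$ for the coordinates of $z$. The orthogonal projection in direction $\theta$ is $P_\theta$. It is often easier to use
\[
\pi_t(z)=x(z)+t\,y(z),\qquad t\in\R,
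\]
which is a multiple of $P_{\arctan t}$. The same symbols act on measures by push-forward, and $S_c\nu$ is the push-forward of $\nu$ under multiplication by $c$. Hausdorff dimension is denoted by $\dim$, and $e(\xi)=e^{2\pi\sqrt{-1}\,\xi}$. We fix a smooth Littlewood--Paley decomposition of $\R$. Its $N$th operator $\Delta_N$ has multiplier supported in $\{2^{N-1}\le|\xi|\le2^{N+1}\}$. The notation $X\lesssim Y$ means $X\le CY$, and the dependence of $C$ is described where it matters.

\section{Projections that Contain Intervals}\label{S:results}

A \textbf{self-similar set} is the attractor of a finite iterated function system (IFS) of contracting similarities. The IFS is \textbf{strongly separated} if the images of the attractor under its maps are pairwise disjoint. An \textbf{affine Cantor set} is the attractor of a strongly separated IFS on $\R$ with at least two maps.

\begin{theorem}[Projection theorem]\label{mainthm}
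Let $K\subseteq\R^2$ be a self-similar set with $\dim(K)>1$. For almost every $\theta$, the set $P_\theta(K)$ is the closure of its interior.
\end{theorem}

\begin{theorem}[Sum theorem]\label{sumthm}
Let $K,K'\subseteq\R$ be self-similar sets with $\dim(K)+\dim(K')>1$. For almost every $t\in\R$, the set $K+tK'$ is the closure of its interior.
\end{theorem}

\begin{corollary}[Palis's dichotomy for typical affine pairs]\label{palis}
Let $K,K'$ be affine Cantor sets. For almost every $t$, the set $K+tK'$ either has measure zero or contains an interval. In particular, this dichotomy holds for $K+K'$ for Lebesgue almost every choice of the ratios and translations that define the two sets.
\end{corollary}

Peres and Solomyak \cite{PSo00} asked whether a self-similar subset of the line can have positive measure and empty interior. The next result shows that typical translations give intervals. Feng and Feng \cite{FF23} obtained this conclusion when $\sum r_i^2>1$ and $\max r_i<1/2$.

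\begin{corollary}[Typical translations]\label{translations}
Let $r_1,\dots,r_M>0$ satisfy $\sum_i r_i>1$ and $r_i+r_j<1$ for $i\ne j$, where $M\ge2$. For almost every $b\in\R^M$, the attractor of $\{x\mapsto r_ix+b_i\}_{i=1}^M$ contains an interval.
\end{corollary}

In each of the three settings in the table, we prove that the natural measure has a H\"older continuous projection in almost every direction. The exponent may depend on the direction. Exceptional directions cannot be avoided in this statement, even in the presence of an irrational rotation \cite{Rap17} or of incommensurable ratios \cite{NPS12}.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}
\hline
Result & Strongly separated system of dimension greater than one\\
\hline
Theorem \ref{norotthm} & one common ratio, no rotation\\
Theorem \ref{rotthm} & one common ratio and one common rotation\\
Theorem \ref{prodthm} & product of two systems on the line, each with one ratio\\
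\hline
\end{tabular}
\end{center}

\section{Preliminaries on Iterated Function Systems}\label{S:prelim}

\begin{definition}[Uniform IFS]
Let $\lambda\in\C$ with $0<|\lambda|<1$, and let $D\subseteq\C$ be finite. The \textbf{uniform IFS} $(\lambda,D)$ consists of the maps $z\mapsto\lambda z+a$, $a\in D$. Its \textbf{dimension} is $\log\#D/\log|\lambda|^{-1}$. Its \textbf{natural measure} $\mu_{\lambda,D}$ is the law of $\sum_{n\ge0}\lambda^nX_n$, where the $X_n$ are independent and uniform on $D$. For a uniform IFS on the line, we require $\lambda\in(0,1)$ and $D\subseteq\R$.
\end{definition}

The support of $\mu_{\lambda,D}$ is the attractor. Passing to an iterate of the IFS does not change the measure, the dimension, or strong separation. The following reduction is essentially \cite[Proposition 6]{PSh09}. We include the argument to make it clear that no separation is needed.

\begin{lemma}[Uniform subsystems]\label{uniform}
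Let $K$ be a self-similar set in $\R$ or $\R^2$, and let $0<\sigma<\dim(K)$. Then $K$ contains the attractor of a strongly separated uniform IFS of dimension greater than $\sigma$.
\end{lemma}

\begin{proof}
Choose $\sigma'\in(\sigma,\dim(K))$, and let $r_*$ be the smallest ratio in an IFS for $K$. For small $\rho$, the set $K$ contains at least $\rho^{-\sigma'}$ points that are $3\rho\diam(K)$-separated. Each of them lies in $f(K)$ for some composition $f$ of the maps whose ratio is in $(r_*\rho,\rho]$. These images of $K$ are pairwise disjoint.

The linear part of each such $f$ is $z\mapsto\lambda z$ or $z\mapsto\lambda\bar z$, where $\lambda$ is a product of $O(\log\rho^{-1})$ numbers from a fixed finite set. Hence only $(\log\rho^{-1})^{O(1)}$ linear parts occur. Keep the maps that have the most common one. They form a strongly separated IFS whose attractor lies in $K$, and its dimension exceeds $\sigma$ when $\rho$ is small. If these maps reverse orientation, we pass to the second iterate.
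\end{proof}

The product of two uniform systems need not be self-similar, so we work in a slightly larger class.

\begin{definition}[Layered measures]\label{layered}
Let $1<s\le2$, and let $A_1,A_2,\dots$ be finite non-empty subsets of $\R^2$. For $0\le i<j$, write $A_{i,j}=A_{i+1}+\dots+A_j$. Suppose that there is $C_0\ge1$ such that
\begin{enumerate}
\item[(L1)] $|a|\le C_02^{-j}$ for all $a\in A_j$;
\item[(L2)] sums $a_{i+1}+\dots+a_j$ that come from different choices of the digits $a_n\in A_n$ are at least $C_0^{-1}2^{-j}$ apart;
\item[(L3)] $C_0^{-1}2^{s(j-i)}\le\#A_{i,j}\le C_02^{s(j-i)}$.
\end{enumerate}
Let $\mu_i$ be the law of $\sum_{j>i}X_j$, where the $X_j$ are independent and uniform on $A_j$. We call $\mu=\mu_0$ a \textbf{layered measure} of dimension $s$.
\end{definition}

The measure $\mu_i$ is supported in $B(0,C_02^{-i})$, and for $i<j$,
\begin{equation}\label{translates}
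\mu_i=\frac1{\#A_{i,j}}\sum_{z\in A_{i,j}}\mu_j(\,\cdot-z).
\end{equation}

\begin{lemma}[Examples]\label{examples}
\begin{enumerate}
\item[(a)] If $(\lambda,D)$ is strongly separated and has dimension $s>1$, then $\mu=\mu_{\lambda,D}$ is layered of dimension $s$. Moreover, $S_{2^i}\mu_i=S_c\mu$ for some $c=c(i)$ with $|\lambda|<|c|\le1$.
\item[(b)] Let $\nu_1,\nu_2$ be the natural measures of strongly separated uniform systems on the line, with ratios $r_1,r_2$ and with dimensions whose sum is $s>1$. Then $\mu=\nu_1\times\nu_2$ is layered of dimension $s$. Moreover, $S_{2^i}\mu_i=S_{c_1}\nu_1\times S_{c_2}\nu_2$ for some $c_1\in(r_1,1]$ and $c_2\in(r_2,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $A_j$ be the sum of the sets $\lambda^nD$ with $2^{-j}<|\lambda|^n\le2^{1-j}$, an empty sum being $\{0\}$. Conditions (L1) and (L3) follow by counting such $n$. By strong separation, digit sequences that first differ at position $n$ give points at distance $\gtrsim|\lambda|^n$. Padding two finite sequences with the same digits yields (L2). The formula for $\mu_i$ holds with $c=2^i\lambda^n$, where $n$ is the least index with $|\lambda|^n\le2^{-i}$. For (b), make the same construction in each coordinate.
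\end{proof}

\begin{lemma}[Separated projections]\label{separated}
Let $\mu$ be layered. For almost every $t$ and all sufficiently large $N$, the points $\pi_t(z)$ with $z\in A_{0,\lfloor N/6\rfloor}$ are distinct and $2^{-N}$-separated.
\end{lemma}

\begin{proof}
Restrict $t$ to a bounded interval, and put $a=\lfloor N/6\rfloor$. Let $z\ne z'$ belong to $A_{0,a}$. By (L2), for large $N$ the inequality $|\pi_t(z-z')|<2^{-N}$ is only possible if $|y(z-z')|\gtrsim2^{-a}$. In that case it holds on a set of $t$ of length $\lesssim2^{a-N}$. There are $\lesssim2^{4a}$ pairs, and $2^{5a-N}\le2^{-N/6}$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

We also need directions in which no slice is much larger than average.

\begin{definition}[Regular slopes]\label{regular}
Let $\mu$ be layered. A bounded Borel set $\Theta\subseteq\R$ is \textbf{uniformly regular} if for every $\eta>0$ there is $C_\eta$ such that
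\begin{equation}\label{slicebound}
\#\{z\in A_{i,j}:|\pi_t(z)-u|\le2^{-j}\}\le C_\eta2^{(s-1+\eta)(j-i)}
\end{equation}
for all $t\in\Theta$, $u\in\R$ and $0\le i<j$. A slope $t$ is \textbf{regular} if $\{t\}$ is uniformly regular.
\end{definition}

Widening the strip in \eqref{slicebound} by a constant factor only changes $C_\eta$. We call a family of probability measures on $\R$ \textbf{diffuse} if for every $\eta>0$ there is $C$ such that $\nu(B(u,\rho))\le C\rho^{1-\eta}$ for all members $\nu$, all $u\in\R$ and all $0<\rho\le1$.

\begin{lemma}[A test for regularity]\label{test}
If $\{\pi_tS_{2^i}\mu_i:i\ge0\}$ is diffuse, then $t$ is regular.
\end{lemma}

\begin{proof}
By \eqref{translates}, each point counted in \eqref{slicebound} contributes mass $1/\#A_{i,j}$ to the $\pi_t\mu_i$-measure of a fixed interval of length $\lesssim2^{-j}$. That measure is $\lesssim_\eta2^{-(1-\eta)(j-i)}$. Now use (L3).
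\end{proof}

\begin{theorem}[Shmerkin {\cite[Theorems 6.2, 7.1 and 8.2]{Shm19}}]\label{shmerkin}
The following families are diffuse.
\begin{enumerate}
\item[(a)] The single measure $\mu_{r,D}$, where $(r,D)$ is a uniform IFS on the line of dimension greater than one with the following property: for some $R$ and infinitely many $n$, the $(\#D)^n$ sums $\sum_{j<n}r^jd_j$ are distinct and $r^{Rn}$-separated.
\item[(b)] The family of all $P_\theta\mu_{\lambda,D}$, where $(\lambda,D)$ is strongly separated, has dimension greater than one, and satisfies $\arg\lambda\notin\pi\Q$.
\item[(c)] The family $\{\nu_1*S_t\nu_2:t\in J\}$, where $\nu_1,\nu_2$ are as in Lemma \ref{examples}(b), $\log r_1/\log r_2\notin\Q$, and $J\subseteq(0,\infty)$ is compact.
\end{enumerate}
\end{theorem}

The cited theorems say that these measures have $L^q$ dimension one for every $q>1$, uniformly within each family. Diffuseness follows by bounding one term of the $L^q$ sum by the whole sum and taking $q$ large; see \cite[Lemma 1.7]{Shm19}. Part (c) is stated there for $t$ in one fundamental interval. It extends to any compact $J$ because each $\nu_j$ is an average of translates of $S_{r_j}\nu_j$.

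\section{Additive Energy of Slices}\label{S:energy}

In this section and the next, $\mu$ is a layered measure of dimension $s$, the set $\Theta$ is uniformly regular, and $\eps\le1/100$ is the reciprocal of an integer. Implicit constants may depend on $\mu$ and $\Theta$.

A slice of $A_{i,i+L}$ has roughly $2^{(s-1)L}$ points at most, and their heights range over roughly $2^L$ intervals of length $2^{-i-L}$. We show that a long signed sum of these heights is spread almost as evenly as possible.

\begin{proposition}[Energy bound]\label{energy}
Given $R\ge1$, there are positive integers $\ell,k$ and a constant $C$ for which the following holds, with $m=2k-1$. Let $t\in\Theta$, let $i\ge0$, let $L$ be a positive multiple of $\ell$, and let $u,y_0\in\R$. Put
\[
S=\{z\in A_{i,i+L}:|\pi_t(z)-u|\le R2^{-i-L}\}.
\]
For any fixed choice of signs, the number of $(z_1,\dots,z_m)\in S^m$ with
\begin{equation}\label{relation}
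|\pm y(z_1)\pm\dots\pm y(z_m)-y_0|\le Rk2^{-i-L}
\end{equation}
is at most $C2^{(s-1)mL-(1-7\eps)L}$.
\end{proposition}

\begin{proof}
Set $\eta=(s-1)\eps^2/8$. We will take $\ell$ large, with $h=\eps\ell$ an integer, and then $k$ so large that
\[
m\ge\max\{4^\ell,\eta^{-1}\}.
\]
Until the last paragraph of the proof, implicit constants may depend on $R$ and $\eps$, but not on $\ell$ or $k$. We may assume that $S\neq\varnothing$.

\smallskip
\emph{Step 1: The tree of the slice.}
Write $L=n\ell$ and $\rho_j=2^{-i-j\ell}$. For $z\in S$ and $0\le j\le n$, let $z^{(j)}$ be the sum of the first $j\ell$ digits of $z$. It is well defined by (L2), and $|z-z^{(j)}|\le C_0\rho_j$. These partial sums are the nodes of a tree with root $0$ and leaves $S$.

A node of level $j+1$ projects to within $O(\rho_{j+1})$ of $u$. By \eqref{slicebound}, each node therefore has at most
\[
B=C'2^{(s-1+\eta)\ell}
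\]
children, where $C'\lesssim1$.

Now fix a node of level $j$, and consider those of its children whose heights lie in an interval of length $O(2^{-h}\rho_j)$. They lie in a disc of radius $O(2^{-h}\rho_j)$. By (L2), there are $O(1)$ possibilities for the first $h$ of their $\ell$ new digits. By \eqref{slicebound}, there are then $\lesssim2^{(s-1+\eta)(\ell-h)}$ possibilities for the rest. After enlarging $C'$, the number of such children is at most $B2^{-(s-1)h}$.

\smallskip
\emph{Step 2: Thin nodes are rare.}
Let $Z$ be uniform on $S$, and let $Y=y(Z)$. For a child $c$ of a node $Q$, write $p(c\,|\,Q)$ for the probability that $Z$ passes through $c$, given that it passes through $Q$. Call a node $Q$ of level $j<n$ \emph{thin} if
\[
\operatorname{Var}\big(\E[Y\,|\,Z^{(j+1)}]\;\big|\;Z^{(j)}=Q\big)<(2^{-2h}\rho_j)^2 .
\]
The conditional expectation here is within $C_0\rho_{j+1}$ of the height of the child. By Chebyshev's inequality, the children of a thin node have heights in an interval of length $O(2^{-h}\rho_j)$, apart from a set of children of total probability at most $2^{-2h}$.

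Cauchy--Schwarz gives $\sum_cp(c\,|\,Q)^{1/2}\le B^{1/2}$ for every node. For a thin node, Step 1 gives the stronger bound
\[
\sum_cp(c\,|\,Q)^{1/2}\le(B2^{-(s-1)h})^{1/2}+(B2^{-2h})^{1/2}\le\beta^{-1}B^{1/2},
\qquad\beta:=\tfrac12\,2^{(s-1)h/2}.
\]
Let $b(z)$ be the number of thin ancestors of $z\in S$. The transition probabilities along any path multiply to $1/\#S$. Summing from the leaves to the root, we obtain $(\#S)^{-1/2}\sum_z\beta^{b(z)}\le B^{n/2}$. Since $\#S\le B^n$, it follows that
\[
\sum_{z\in S}\beta^{b(z)}\le B^n .
\]
For large $\ell$, we have $\beta\ge1$ and
\[
B\beta^{-\eps}=2^\eps C'2^{(s-1-3\eta)\ell}\le2^{(s-1-\eta)\ell}.
\]
Hence the number of tuples in $S^m$ with $\sum_lb(z_l)\ge\eps mn$ is at most
\begin{equation}\label{manythin}
(B\beta^{-\eps})^{mn}\le2^{(s-1-\eta)mL}\le2^{(s-1)mL-L}.
\end{equation}

\smallskip
\emph{Step 3: The remaining tuples.}
Let $Z_1,\dots,Z_m$ be independent copies of $Z$, and let $\F_j$ be generated by $Z_1^{(j)},\dots,Z_m^{(j)}$. Define
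\[
M_j=\E\Big[\sum_{l=1}^m\pm y(Z_l)\;\Big|\;\F_j\Big],\qquad
w_j=\sqrt m\,\rho_j,\qquad
\phi_j=\exp\big(-|M_j-y_0|/w_j\big).
\]
Call the level $j<n$ \emph{good} if at most half of the nodes $Z_1^{(j)},\dots,Z_m^{(j)}$ are thin. This event belongs to $\F_j$.

Given $\F_j$, the increment $M_{j+1}-M_j$ is a sum of $m$ independent centered variables of size $O(\rho_j)$. At a good level, its variance is at least $\frac m2(2^{-2h}\rho_j)^2$. Also $w_{j+1}\ge\rho_j$, because $m\ge4^\ell$. The Berry--Esseen theorem shows that, at a good level, $M_{j+1}$ lies in any given interval of length $w_{j+1}$ with conditional probability
\begin{equation}\label{BE}
\lesssim\frac{w_{j+1}+\rho_j}{\sqrt m\,2^{-2h}\rho_j}\lesssim2^{-(1-2\eps)\ell}.
\end{equation}

Since $w_{j+1}\le w_j/2$, the triangle inequality gives $\phi_{j+1}\le\phi_jUV$, where
\[
U=\exp\big(|M_{j+1}-M_j|/w_j\big),\qquad
V=\exp\big(-|M_{j+1}-y_0|/(2w_{j+1})\big).
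\]
Hoeffding's lemma gives $\E[U^{1/\eps}\,|\,\F_j]\lesssim1$. As $V\le1$, H\"older's inequality yields
\[
\E[\phi_{j+1}\,|\,\F_j]\lesssim\phi_j\,\E[V\,|\,\F_j]^{1-\eps}.
\]
At a good level, summing \eqref{BE} over intervals gives $\E[V\,|\,\F_j]\lesssim2^{-(1-2\eps)\ell}$. Take $\ell$ large enough for $2^{\eps\ell}$ to absorb the implicit constants. If $g_j$ denotes the number of good levels among $0,\dots,j-1$, then
\[
\phi_j\,2^{-\eps\ell j+(1-3\eps)\ell g_j},\qquad0\le j\le n,
\]
is a supermartingale whose initial value is at most one.

From now on, constants may depend on $k$. If $\sum_lb(Z_l)<\eps mn$, then $g_n\ge(1-2\eps)n$. If \eqref{relation} holds, then $\phi_n\ge\exp(-Rk/\sqrt m)$. By Markov's inequality, the probability that both occur is
\[
\lesssim2^{\eps L-(1-3\eps)(1-2\eps)L}\le2^{-(1-6\eps)L}.
\]
Finally, \eqref{slicebound} with $\eps/m$ in place of $\eta$ gives $(\#S)^m\lesssim2^{(s-1)mL+\eps L}$. Multiplying the last two bounds and adding \eqref{manythin} completes the proof.
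\end{proof}

\section{A Criterion for Continuous Projections}\label{S:criterion}

This section proves the general result behind all of our applications.

\begin{theorem}[Continuity criterion]\label{criterion}
Let $\mu$ be a layered measure of dimension $s>1$. For almost every regular slope $t$, the measure $\pi_t\mu$ has a H\"older continuous density.
\end{theorem}

\subsection{A high moment estimate}

The measure $\pi_t\mu_a$ has unit mass and lives on an interval of length about $2^{-a}$. The natural size for the $q$th power of its $L^q$ norm is therefore $2^{(q-1)a}$. At frequency $2^N$, we gain almost the whole factor $2^{-(N-a)}$ over this size.

\begin{proposition}[Moment bound]\label{moment}
There are an even integer $q$ and a constant $C$ such that, for all integers $0\le a\le N/2$,
\[
\int_\Theta\|\Delta_N\pi_t\mu_a\|_q^q\,dt\le C\,2^{(q-1)a-(N-a)+11\eps N}.
\]
\end{proposition}

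\begin{proof}
Let $R$ be a large constant that depends only on $C_0$ and $\sup_{t\in\Theta}|t|$. Take $\ell$, $k$ and $m=2k-1$ from Proposition \ref{energy}, and put $q=2k$. We may assume that $N$ is large. Let $L$ be the largest multiple of $\ell$ with
\begin{equation}\label{Lchoice}
qL\le\eps N.
\end{equation}
Constants may now depend on $\eps$ and $k$, so $L$ is comparable to $N$. We call a quantity \emph{negligible} if it is $O_H(2^{-HN})$ for every $H$.

\smallskip
\emph{Step 1: Narrow frequency bands.}
Choose a Schwartz function $\psi$ such that $\hat\psi$ is supported in $[-1,1]$ and $\sum_{v\in\Z}\hat\psi(\xi-v)=1$. Define $\psi_v$ by $\hat\psi_v(\xi)=\hat\psi(2^{L-N}\xi-v)$. For every finite measure $\nu$,
\begin{equation}\label{bands}
\|\Delta_N\nu\|_q\lesssim\sum_{2^{L-2}\le|v|\le2^{L+2}}\|\psi_v*\nu\|_q .
\end{equation}
Fix one such $v$, and put $\omega=2^{N-L}v$. Then $2^{N-2}\le|\omega|\le2^{N+2}$, and $\hat\psi_v$ is supported within $2^{N-L}$ of $\omega$. For every $H$,
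\begin{equation}\label{decay}
|\psi_v(u)|\lesssim_H2^{N-L}(1+2^{N-L}|u|)^{-H}.
\end{equation}

Also fix $t_0\in\Theta$. Let $\chi(t)=\chi_0(2^L(t-t_0))$, where $\chi_0\ge0$ is a fixed smooth function that equals one on $[-1,1]$ and is supported in $[-2,2]$. Define
\[
F_i(t,u)=(\psi_v*\pi_t\mu_i)(u),\qquad I_i=\iint|F_i(t,u)|^q\chi(t)\,du\,dt .
\]

\smallskip
\emph{Step 2: One scale.}
We claim that, whenever $i+3L\le N$,
\begin{equation}\label{onestep}
I_i\lesssim2^{-(m+1-7\eps)L}I_{i+L}+\text{a negligible term}.
\end{equation}
For $z\in A_{i,i+L}$, write $G_z(t,u)=F_{i+L}(t,u-\pi_t(z))$. By \eqref{translates}, $F_i$ is the average of the functions $G_z$. Thus $I_i$ is the average, over $(z_1,\dots,z_{2k})\in A_{i,i+L}^{2k}$, of
\[
J=\iint G_{z_1}\cdots G_{z_k}\,\overline{G_{z_{k+1}}\cdots G_{z_{2k}}}\;\chi(t)\,du\,dt .
\]
H\"older's inequality and translation invariance in $u$ give $|J|\le I_{i+L}$. We show that $J$ is negligible unless both
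\begin{equation}\label{samestrip}
|\pi_{t_0}(z_l)-\pi_{t_0}(z_1)|\le R2^{-i-L}\quad\text{for all }l
\end{equation}
and
\begin{equation}\label{balanced}
\Big|\sum_{l\le k}y(z_l)-\sum_{l>k}y(z_l)\Big|\le Rk2^{-i-L}.
\end{equation}

For $t\in\operatorname{supp}\chi$, we have $|\pi_t(z)-\pi_{t_0}(z)|\le2C_02^{-i-L}$. Moreover, $2^{N-L}2^{-i-L}\ge2^L$. By \eqref{decay}, the function $G_z(t,\cdot)$ therefore has negligible $L^1$ norm outside the interval of radius $\frac R22^{-i-L}$ about $\pi_{t_0}(z)$. If \eqref{samestrip} fails, two of these intervals are disjoint. Since $|G_z|\lesssim2^N$, the integral $J$ is then negligible.

For the second condition, write
\[
G_z(t,u)=\iint\hat\psi_v(\xi)\,e\big(\xi(u-\pi_t(z+z'))\big)\,d\xi\,d\mu_{i+L}(z').
\]
For fixed $u$, the product of the $2k$ factors in $J$ is a superposition, of total mass $O(2^{qN})$, of exponentials $t\mapsto e(-\tau t)$. Their frequencies have the form
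\[
\tau=\sum_{l=1}^{2k}\pm\xi_l\big(y(z_l)+y(z_l')\big),
\]
with the signs from \eqref{balanced}. Here $|\xi_l-\omega|\le2^{N-L}$, $|z_l|\le C_02^{-i}$ and $|z_l'|\le C_02^{-i-L}$. Consequently,
\[
\Big|\tau-\omega\sum_l\pm y(z_l)\Big|\le18kC_02^{N-i-L}.
\]
If \eqref{balanced} fails and $R\ge100C_0$, then $|\tau|\ge2^{N-i-L}\ge2^{2L}$. In that case $\hat\chi(\tau)$ is negligible, so the integral in $t$ is negligible uniformly in $u$. The contribution from $u$ outside a fixed bounded interval is negligible by \eqref{decay}. Hence $J$ is negligible.

Now fix $z_1$ and apply Proposition \ref{energy} to $(z_2,\dots,z_{2k})$. By (L3), the proportion of tuples that satisfy both \eqref{samestrip} and \eqref{balanced} is
\[
\lesssim2^{-smL}\,2^{(s-1)mL-(1-7\eps)L}=2^{-(m+1-7\eps)L}.
\]
This proves \eqref{onestep}.

\smallskip
\emph{Step 3: Iteration.}
Apply \eqref{onestep} with $i=a,a+L,\dots$ until reaching an index $i^*\in(N-3L,N-2L]$. The number of steps is bounded independently of $N$. Since $\|F_{i^*}(t,\cdot)\|_1\lesssim1$ and $\|F_{i^*}(t,\cdot)\|_\infty\lesssim2^N$, we have $I_{i^*}\lesssim2^{mN-L}$. Using \eqref{Lchoice}, we obtain
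\[
I_a\lesssim2^{-(m+1-7\eps)(N-a-3L)}\,2^{mN-L}\le2^{ma-(N-a)+10\eps N}\,2^{-L}.
\]
The set $\Theta$ is covered by $O(2^L)$ intervals of radius $2^{-L}$ with centers $t_0\in\Theta$. Summing over these intervals removes the last factor. Summing over $v$ in \eqref{bands} costs a further $O(2^{qL})=O(2^{\eps N})$, and the result follows.
\end{proof}

\subsection{From moments to uniform bounds}

Passing from $L^q$ to $L^\infty$ at frequency $2^N$ would ordinarily cost the whole gain in Proposition \ref{moment}. Separated projections supply the additional power that we need.

\begin{proof}[Proof of Theorem \ref{criterion}]
Work in a bounded interval of slopes, and let $\delta>0$. For each $j\ge1$, the best constant in \eqref{slicebound} with $\eta=1/j$ is a Borel function of $t$, and it is finite at regular slopes. It is therefore bounded on the regular slopes outside a set of measure $\delta2^{-j}$. Thus all regular slopes in the interval, apart from a set of measure $\delta$, lie in a uniformly regular set $\Theta$. It suffices to treat almost every $t\in\Theta$.

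Choose $\eps\le(s-1)/100$, and take $q$ from Proposition \ref{moment}. Put
\[
a=\lfloor N/6\rfloor,\qquad f_N=\Delta_N\pi_t\mu_a .
\]
By Proposition \ref{moment}, Markov's inequality and the Borel--Cantelli lemma, almost every $t\in\Theta$ satisfies
\begin{equation}\label{typical}
\|f_N\|_q^q\le2^{(q-1)a-(N-a)+12\eps N}
\end{equation}
for all large $N$. Fix such a $t$ for which the conclusion of Lemma \ref{separated} also holds, and let $N$ be large.

By \eqref{translates}, for every $u\in\R$,
\begin{equation}\label{average}
\Delta_N\pi_t\mu(u)=\frac1{\#A_{0,a}}\sum_{z\in A_{0,a}}f_N(u-\pi_t(z)).
\end{equation}
The measure $\pi_t\mu_a$ is supported in an interval of radius $O(2^{-a})$ about the origin, and the kernel of $\Delta_N$ decays rapidly at scale $2^{-N}$. For a suitable constant $C$, the terms with $|u-\pi_t(z)|>C2^{-a}$ therefore contribute $O(2^{-N})$ to \eqref{average}. By \eqref{slicebound}, the number of remaining terms is $\lesssim2^{(s-1+\eps/q)a}$.

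The points $u-\pi_t(z)$ are $2^{-N}$-separated, and $\hat f_N$ is supported in $[-2^{N+1},2^{N+1}]$. Hence
\begin{equation}\label{sampling}
\sum_{z\in A_{0,a}}|f_N(u-\pi_t(z))|^q\lesssim2^N\|f_N\|_q^q .
\end{equation}
Indeed, $f_N=f_N*\Psi_N$, where $\Psi_N=2^N\Psi(2^N\cdot)$ for a fixed Schwartz function $\Psi$. This gives $|f_N|^q\lesssim|f_N|^q*|\Psi_N|$, and summing over the separated points proves \eqref{sampling}.

Apply H\"older's inequality to the remaining terms of \eqref{average}, and use \eqref{typical} and \eqref{sampling}. The $q$th power of their contribution is
\[
\lesssim2^{-saq}\cdot2^{(s-1)a(q-1)+\eps a}\cdot2^N\cdot2^{(q-1)a-(N-a)+12\eps N}
\le2^{-(s-1)a+13\eps N}.
\]
By our choices of $a$ and $\eps$, it follows that
\[
\|\Delta_N\pi_t\mu\|_\infty\lesssim2^{-(s-1)N/(30q)}.
\]
The Littlewood--Paley series of $\pi_t\mu$ therefore converges uniformly to a H\"older continuous function.
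\end{proof}

\section{The Rotation-Free Case}\label{S:norot}

Without rotations, a single measure on the line controls the slices at every scale.

\begin{theorem}[Continuous projections without rotations]\label{norotthm}
Let $(r,D)$ be a strongly separated uniform IFS in the plane, with $r\in(0,1)$ and dimension greater than one. For almost every $t$, the measure $\pi_t\mu_{r,D}$ has a H\"older continuous density.
\end{theorem}

\begin{proof}
By Lemma \ref{examples}(a), $\mu=\mu_{r,D}$ is layered. The set $A_{0,a}$ consists of the sums $\sum_{j<n}r^jd_j$, where $n$ is the least index with $r^n\le2^{-a}$. Lemma \ref{separated} therefore shows that, for almost every $t$, the map $\pi_t$ is injective on $D$ and $(r,\pi_t(D))$ satisfies the hypothesis of Theorem \ref{shmerkin}(a). For such $t$, the measure $\pi_t\mu=\mu_{r,\pi_t(D)}$ is diffuse.

Each $\pi_tS_{2^i}\mu_i$ is a dilate of $\pi_t\mu$ by a factor in $(r,1]$. By Lemma \ref{test}, almost every slope is regular, and Theorem \ref{criterion} applies.
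\end{proof}

\section{The Rotational Case}\label{S:rot}

With a rotation, a fixed slope meets different generations at different angles. We need control at all of these angles, which is provided by the uniformity in Theorem \ref{shmerkin}(b).

\begin{theorem}[Continuous projections with rotations]\label{rotthm}
Let $(\lambda,D)$ be a strongly separated uniform IFS in the plane, with dimension greater than one. For almost every $\theta$, the measure $P_\theta\mu_{\lambda,D}$ has a H\"older continuous density.
\end{theorem}

\begin{proof}
If $\arg\lambda\in\pi\Q$, then some iterate of the IFS is rotation-free, and we use Theorem \ref{norotthm}. Otherwise, let $\mu=\mu_{\lambda,D}$ and fix $t$. By Lemma \ref{examples}(a), each $\pi_tS_{2^i}\mu_i$ is a dilate of an orthogonal projection of $\mu$, by a factor that is bounded above and below independently of $i$. Theorem \ref{shmerkin}(b) and Lemma \ref{test} show that every slope is regular. Theorem \ref{criterion} gives the result.
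\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Lemma \ref{uniform}, $K$ contains the support of a measure to which Theorem \ref{rotthm} applies. A continuous probability density is positive on some interval. Hence $P_\theta(K)$ contains an interval for almost every $\theta$.

The same holds simultaneously for the countably many sets $f(K)$, where $f$ is a finite composition of maps in the IFS. Every point of $K$ lies in such sets of arbitrarily small diameter. Thus the interior of $P_\theta(K)$ is dense in $P_\theta(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{translations}]
Let $\widetilde K\subseteq\R^M$ be the attractor of the maps $x\mapsto r_ix+e_i$, where $e_1,\dots,e_M$ is the standard basis. Their fixed points span a simplex. The $i$th map sends this simplex to the part where the $i$th barycentric coordinate is at least $1-r_i$. These parts are disjoint because $r_i+r_j<1$. So $\dim(\widetilde K)$ equals the similarity dimension, which is greater than one.

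The attractor in the statement is $K_b=\{b\cdot x:x\in\widetilde K\}$. The set $\{(b\cdot x,b'\cdot x):x\in\widetilde K\}$ is self-similar in the plane, and its image under $\pi_t$ is $K_{b+tb'}$. For almost every $(b,b')$, it has dimension greater than one by the Marstrand--Mattila projection theorem \cite{Mat95}. Theorem \ref{mainthm} shows that $K_{b+tb'}$ contains an interval for almost every $(b,b',t)$. The set of $b$ for which $K_b$ contains an interval is $F_\sigma$, so Fubini's theorem finishes the proof.
\end{proof}

\section{Sums of Cantor Sets}\label{S:sums}

\begin{theorem}[Continuous convolutions]\label{prodthm}
Let $\nu_1,\nu_2$ be the natural measures of strongly separated uniform systems on the line whose dimensions add up to more than one. For almost every $t$, the measure $\nu_1*S_t\nu_2$ has a H\"older continuous density.
\end{theorem}

\begin{proof}
Let $\mu=\nu_1\times\nu_2$, so that $\pi_t\mu=\nu_1*S_t\nu_2$. If $\log r_1/\log r_2\in\Q$, then suitable iterates of the two systems have the same ratio. Their product is a strongly separated rotation-free IFS, and Theorem \ref{norotthm} applies.

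Otherwise, let $t>0$. By Lemma \ref{examples}(b),
\[
\pi_tS_{2^i}\mu_i=S_{c_1}\big(\nu_1*S_{tc_2/c_1}\nu_2\big),
\]
where $c_1\in(r_1,1]$ and $tc_2/c_1\in[tr_2,t/r_1]$. Theorem \ref{shmerkin}(c) and Lemma \ref{test} show that $t$ is regular, so Theorem \ref{criterion} handles almost every $t>0$. For negative $t$, reflect the second system.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sumthm}]
Apply Lemma \ref{uniform} to $K$ and $K'$, keeping the sum of the dimensions greater than one. Theorem \ref{prodthm} then shows that $K+tK'$ contains an interval for almost every $t$. The same is true simultaneously for all pairs $f(K),f'(K')$, where $f$ and $f'$ are finite compositions of the defining maps. Hence the interior is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{palis}]
If $\dim(K)+\dim(K')>1$, use Theorem \ref{sumthm}. Otherwise, both sets are Ahlfors regular and $\mathcal H^1(K\times K')<\infty$. The two coordinate projections of $K\times K'$ have measure zero, so this set is purely unrectifiable. By Besicovitch's projection theorem \cite{Mat95}, $K+tK'$ has measure zero for almost every $t$.

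For the last assertion, fix the number of maps in each system. The parameters for which the dichotomy fails form a Borel set. Multiplying all translations of the second system by $t$ replaces $K'$ with $tK'$. The exceptional set therefore meets every line through the origin in these translation variables in a null set. Integration in polar coordinates and Fubini's theorem show that it has measure zero.
\end{proof}

\end{document}
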